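\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\wcol}{\operatorname{wcol}}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Dv}{Dvo\v{r}\'ak}
\newcommand{\Ma}{Masa\v{r}\'{\i}k}

\title{Planar graphs are flexibly 5-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $N$ such that every planar graph with lists of size five has $N$ list colorings which together use every color of every list. In particular, one coloring satisfies a constant fraction of any weighted set of color requests. The same holds for planar graphs of girth at least five with lists of size three, for planar graphs without $4$-cycles with lists of size four, and on all surfaces when the edge-width is at least logarithmic in the genus. This answers questions of \Dv, Norin and Postle and of Choi et al. We also prove the conjecture of \Dv\ and Mnich that planar graphs of girth at least five have fractional chromatic number bounded away from~$3$. All of these results rest on one general theorem: in a class of bounded expansion, a linear bound on the size of obstructions to precoloring extension implies flexibility.
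\end{abstract}

\section{Introduction}

Graphs are finite and simple. Thomassen proved that planar graphs are $5$-choosable~\cite{T94} and that planar graphs of girth at least five are $3$-choosable~\cite{T95}. How much of such a coloring can be prescribed?

Postle and Thomas~\cite{PT1} began a series of papers on this question by proving that, in Thomassen's theorem, any two vertices of the outer face may have lists of size two. Their program led to the theorem~\cite{PT2} that, on a surface of Euler genus $g$, the extendability of precolorings of a set $S$ is decided by a subgraph on $O(|S|+g)$ vertices. One consequence is Albertson's conjecture, first proved in~\cite{DLMP}: in a planar graph with lists of size five, any precoloring of vertices that are far apart extends.

A distance condition gives little when the graph has vertices of large degree. \Dv, Norin and Postle~\cite{DNP} proposed to allow requests everywhere and to satisfy a constant fraction of them. A graph $G$ with a list assignment $L$ is \emph{weighted $\eps$-flexible} if, for all nonnegative weights $\omega(v,a)$ with $v\in V(G)$ and $a\in L(v)$, some $L$-coloring $\phi$ satisfies
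\[
\sum_v\omega(v,\phi(v))\ \ge\ \eps\sum_{v,a}\omega(v,a).
\]
It is \emph{$\eps$-flexible} if this holds for $0$--$1$ weights that request at most one color at each vertex. They asked whether, for some absolute $\eps>0$, planar graphs with lists of size five are weighted $\eps$-flexible, or at least $\eps$-flexible \cite[Problem~3]{DNP}. They asked the same for girth five and lists of size three \cite[Problem~4]{DNP}, and raised both questions for locally planar graphs.

\subsection*{Previous results}

To our knowledge, the best results for planar graphs were as follows.
\begin{itemize}
\item For all planar graphs, lists of size six give flexibility and lists of size seven give weighted flexibility~\cite{DNP}. Lists of size five were known to suffice for subclasses, such as those without $4$-cycles (\Ma~\cite{Mas}) or without $K_4$ minus an edge (Choi et al.~\cite{CCF}).
\item For girth five, lists of size four suffice~\cite{DNP}. Lists of size three suffice for girth six~\cite{DMMP6}.
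\item For triangle-free graphs, lists of size four suffice~\cite{DMMP4}. Cambie, Cames van Batenburg and Zhu~\cite{CCZ} recently obtained the optimal value $\eps=1/4$.
\item Whether lists of size four suffice without $4$-cycles is \cite[Question~3]{CCF}. It was known under further restrictions, for example when intersecting triangles are also excluded~\cite{FLY}.
\end{itemize}

Vertices of large degree are also the obstacle in a problem on fractional coloring. Triangle-free planar graphs can have fractional chromatic number $\chi_f$ arbitrarily close to $3$. \Dv\ and Mnich~\cite{DM} conjectured that this is impossible for girth at least five; see also~\cite{DSV}. \Dv\ and Hu~\cite{DH} proved the conjecture for bounded maximum degree, with a bound that depends on the degree.

\subsection*{New results}

Call a pair $(G,L)$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(A)] all lists have size $5$;
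\item[(B)] $G$ has girth at least five and all lists have size $3$;
\item[(C)] $G$ has no $4$-cycle and all lists have size $4$;
\item[(D)] $G$ has no triangle and all lists have size $4$.
\end{itemize}
The \emph{edge-width} of an embedded graph is the length of a shortest non-contractible cycle, or $\infty$ if there is none. Let $\G_c$ be the class of graphs that, for some $g$, have an embedding of edge-width at least $c\log(g+2)$ in a surface of Euler genus $g$. Logarithms are natural. The class $\G_c$ contains all planar graphs and is closed under taking subgraphs.

\begin{theorem}\label{thm:flex}
There are absolute constants $c$ and $N$ with the following property. If $(G,L)$ is admissible and $G\in\G_c$, then there are $L$-colorings $\phi_1,\dots,\phi_N$ of $G$ such that
\[
\{\phi_1(v),\dots,\phi_N(v)\}=L(v)\qquad\text{for every }v\in V(G).
\]
In particular, $(G,L)$ is weighted $(1/N)$-flexible.
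\end{theorem}

This answers all the flexibility questions above, in their weighted form. We can also satisfy requests that involve several vertices at once, with no condition on where those vertices lie.

\begin{theorem}\label{thm:kwise}
For every $k$ there is $\eps_k>0$ with the following property. If $(G,L)$ is admissible and $G\in\G_c$, with $c$ as in Theorem~\ref{thm:flex}, then there is a random $L$-coloring $\phi$ such that
\[
\Pr(\phi\text{ extends }\rho)\ge\eps_k
\]
for every precoloring $\rho$ of at most $k$ vertices that extends to some $L$-coloring of $G$. The same holds for every $L$-colorable admissible pair of Euler genus at most $g$, without an edge-width assumption, with a constant depending on $k$ and $g$.
\end{theorem}

The same method settles the conjecture of \Dv\ and Mnich.

\begin{theorem}\label{thm:frac}
There is a constant $c_0<3$ such that every planar graph $G$ of girth at least five satisfies $\chi_f(G)\le c_0$.
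\end{theorem}

The main new tool is Theorem~\ref{thm:general}, which applies to arbitrary constraints on the edges of a sparse graph. Requests that crowd around the same vertices cannot be split into boundedly many classes of far-apart requests. Instead we sort them into classes in which any two requests impose \emph{the same} condition on the vertices through which they interact. If a class could not be satisfied, a linear bound on the obstruction would give a request that occupies only a small part of it. That request is then implied by the others, contrary to minimality.

We use as black boxes the linear bound of Postle and Thomas, two theorems of \Dv\ and Hu (for Theorem~\ref{thm:frac} only), and standard facts on weak coloring numbers and degree-choosability. Each is stated where it is used. The use of weakly reachable sets as separators is standard in the theory of sparse graphs~\cite{NO}.

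\section{Linear certificates imply flexibility}\label{sec:general}

A \emph{constraint system} on a graph $G$ gives each vertex $v$ a finite set $L(v)$ of colors, and each edge $uv$ a set of permitted pairs in $L(u)\times L(v)$. A \emph{precoloring} of $S\subseteq V(G)$ is any choice of a color from $L(v)$ for each $v\in S$. It is a \emph{coloring} of $S$ if it gives a permitted pair on every edge of $G[S]$. A coloring of $G$ is a coloring of $V(G)$. A precoloring is \emph{extendable} if it extends to a coloring of $G$.

A \emph{certificate} for $S$ is a set $U$ with $S\subseteq U\subseteq V(G)$ such that every precoloring of $S$ that extends to a coloring of $U$ is extendable. The system is \emph{$C$-linear} if every nonempty $S$ has a certificate of size at most $C|S|$.

Fix a linear order on $V(G)$. Let $R_d[v]$ be the set of vertices $u$ for which there is a path from $v$ to $u$, of length at most $d$, whose least vertex is $u$. Thus $v\in R_d[v]$. Put $R_d[S]=\bigcup_{v\in S}R_d[v]$. The \emph{weak coloring number} $\wcol_d(G)$ is the minimum of $\max_v|R_d[v]|$ over all orders. It was introduced by Kierstead and Yang~\cite{KY}, who showed that for each $d$ it is bounded on planar graphs. The following facts are immediate from the definition.
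\begin{itemize}
\item[(W1)] $R_d[R_d[S]]\subseteq R_{2d}[S]$.
\item[(W2)] If $G[K]$ is connected and $|K|\le d+1$, then $\min K\in R_d[v]$ for every $v\in K$.
\item[(W3)] If $u,u'\in R_d[v]$ and $u<u'$, then $u\in R_{2d}[u']$.
\end{itemize}

\begin{theorem}\label{thm:general}
Let $q,C,k,w$ be positive integers. Consider a $C$-linear constraint system on $G$, with $|L(v)|\le q$ for all $v$, in which $G$ has at least one coloring.
\begin{itemize}
\item[(a)] If $\wcol_{4Ck}(G)\le w$, then there is a random coloring of $G$ that extends each extendable precoloring of at most $k$ vertices with probability at least
\[
\eps=\bigl(m\,2^{q^m}(m+1)^m\bigr)^{-1},\qquad\text{where }m=kw.
\]
\item[(b)] If $\wcol_{8C}(G)\le w$, then there is a set of at most $w\,2^{q^w}(w+1)^w$ colorings of $G$ that contains an extension of each extendable precoloring of one vertex.
\end{itemize}
\end{theorem}

We first set up the proof. Rename the colors separately at each vertex so that $L(v)\subseteq[q]=\{1,\dots,q\}$. Put
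\[
r=Ck,\qquad d=2r,\qquad m=kw,
\]
and fix an order in which $|R_{2d}[v]|\le w$ for all $v$. A \emph{request} is an extendable precoloring $\rho$ whose domain $S_\rho$ satisfies $1\le|S_\rho|\le k$. Define
\[
W_\rho=R_d[S_\rho],\qquad W_\rho^+=R_{2d}[S_\rho].
\]
Then $S_\rho\subseteq W_\rho\subseteq W^+_\rho$ and $|W^+_\rho|\le m$. Write $W_\rho=\{z_1<\dots<z_j\}$. The \emph{type} of $\rho$ is the nonempty set
\[
\bigl\{(\phi(z_1),\dots,\phi(z_j)) : \phi\text{ is a coloring of $G$ extending }\rho\bigr\}\subseteq[q]^j .
\]
There are at most $m\,2^{q^m}$ possible types.

A \emph{labeling} is a map $\lambda:V(G)\to\{0,1,\dots,m\}$. The request $\rho$ is \emph{$\lambda$-active} if $\lambda(z_i)=i$ for $1\le i\le j$ and $\lambda$ vanishes on $W^+_\rho\setminus W_\rho$. Any two $\lambda$-active requests $\rho,\sigma$ of the same type have the following two properties.
\begin{itemize}
\item[(P1)] If $z\in W_\sigma$ and $y\in R_d[z]\cap W_\rho$, then $y\in W_\sigma$.
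\item[(P2)] For every coloring $\phi$ of $G$ extending $\sigma$, some coloring of $G$ extending $\rho$ agrees with $\phi$ on $W_\rho\cap W_\sigma$.
\end{itemize}
For (P1), we have $y\in W_\sigma^+$ by (W1), and $\lambda(y)\ne0$ because $y\in W_\rho$. Since $\sigma$ is active, $y\in W_\sigma$. For (P2), equality of types gives a coloring extending $\rho$ whose sequence of colors on $W_\rho$ equals the sequence of colors of $\phi$ on $W_\sigma$. A common vertex $z$ has position $\lambda(z)$ in both sequences, so the two colorings agree at $z$.

\begin{lemma}\label{lem:key}
Let $\lambda$ be a labeling and let $\F$ be a set of $\lambda$-active requests, all of the same type. Then some coloring of $G$ extends every member of $\F$.
\end{lemma}

\begin{proof}
We use induction on $|\F|$. The cases $|\F|\le1$ hold by assumption, so let $|\F|\ge2$. Put $S=\bigcup_{\rho\in\F}S_\rho$, and choose a certificate $U$ for $S$ with
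\[
|U|\le C|S|\le r|\F|.
\]
It suffices to find a coloring of $U$ that extends every member of $\F$, since its restriction to $S$ is then extendable.

\smallskip\noindent\emph{Step 1: a request that occupies a small part of $U$.}
Let $Z$ be the set of vertices that lie in $W_\rho$ for at least two members $\rho$ of $\F$, and let $H=G[U\setminus Z]$. For $\rho\in\F$, let $B_\rho$ be the set of vertices at distance at most $r$ in $H$ from $S_\rho\setminus Z$.

These sets are pairwise disjoint. Otherwise $H$ contains a path of length at most $d$ from $S_\rho$ to $S_\sigma$ for some $\rho\ne\sigma$. By (W2), its least vertex lies in $W_\rho\cap W_\sigma\subseteq Z$, which is impossible.

We can therefore fix $\rho\in\F$ with $|B_\rho|\le r$. No path of length $r$ in $H$ starts in $S_\rho\setminus Z$, since all of its $r+1$ vertices would lie in $B_\rho$. Hence $B_\rho$ is the union of the vertex sets of the components of $H$ that meet $S_\rho$. (There may be no such components.) By induction, let $\phi$ be a coloring of $G$ extending every member of $\F\setminus\{\rho\}$.

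\smallskip\noindent\emph{Step 2: each of these components can be recolored.}
Let $F$ be a component of $H$ that meets $S_\rho$. Let $A$ be the set of vertices of $U\setminus V(F)$ with a neighbor in $F$, so that $A\subseteq Z$. We claim that some coloring $\phi_F$ of $G$ extends $\rho$ and agrees with $\phi$ on $A$.

This is clear if $A$ is empty. Otherwise let $z=\max A$. Since $z\in Z$, there is $\sigma\in\F\setminus\{\rho\}$ with $z\in W_\sigma$. Consider any $a\in A$. The set $K=V(F)\cup\{a,z\}$ induces a connected graph, meets $S_\rho$, and has at most $r+2\le d+1$ vertices. By (W2), its least vertex $y$ lies in $W_\rho\cap R_d[z]$. By (P1), $y\in W_\sigma$. Thus $y\in Z$, and so $y\notin V(F)$. Since $a\le z$, it follows that $y=a$.

We have shown that $A\subseteq W_\rho\cap W_\sigma$. The claim now follows from (P2).

\smallskip\noindent\emph{Step 3: patching.}
Define $\psi$ on $U$ to equal $\phi_F$ on each component $F$ of $H$ that meets $S_\rho$, and to equal $\phi$ on $U\setminus B_\rho$. If an edge of $G[U]$ has an end in such a component $F$, then $\psi$ agrees with $\phi_F$ on both ends. On both ends of any other edge of $G[U]$, it agrees with $\phi$. So $\psi$ is a coloring of $U$.

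For $\sigma\in\F\setminus\{\rho\}$, the set $S_\sigma\subseteq Z\cup B_\sigma$ is disjoint from $B_\rho$, so $\psi$ extends $\sigma$. By construction, $\psi$ agrees with $\rho$ on $S_\rho\setminus Z$. Finally, each $s\in S_\rho\cap Z$ lies in $W_\rho\cap W_\sigma$ for some $\sigma\in\F\setminus\{\rho\}$, and (P2) gives $\psi(s)=\phi(s)=\rho(s)$. Thus $\psi$ extends every member of $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For every labeling $\lambda$ and every possible type $\tau$, Lemma~\ref{lem:key} gives a coloring $\phi_{\lambda,\tau}$ of $G$ that extends all $\lambda$-active requests of type $\tau$.

For (a), choose $\lambda$ and $\tau$ independently and uniformly at random. A given request is active with probability at least $(m+1)^{-m}$, and its type is chosen with probability at least $(m\,2^{q^m})^{-1}$.

For (b), take $k=1$, so that $d=2C$ and $m=w$. Use an order in which $|R_{4d}[v]|\le w$ for all $v$. Going through the vertices in increasing order, greedily choose $\kappa:V(G)\to[w]$ so that $\kappa(u)\ne\kappa(v)$ whenever $u\in R_{4d}[v]\setminus\{v\}$. By (W3), $\kappa$ is injective on each $R_{2d}[v]$, and hence on each $W^+_\rho$. So every request is active for a labeling of the form $f\circ\kappa$ with $f:[w]\to\{0,\dots,w\}$. The colorings $\phi_{f\circ\kappa,\tau}$ form the required set.
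\end{proof}

\section{Certificates for list coloring}\label{sec:cert}

A list assignment is a constraint system in which the permitted pairs are the pairs of distinct colors. Write $\eg(G)$ for the least Euler genus of a surface in which $G$ embeds.

\begin{proposition}\label{prop:cert}
There is a positive integer $\gamma$ such that, for every admissible pair $(G,L)$, every set $S\subseteq V(G)$ has a certificate of size at most $\gamma(|S|+\eg(G))$.
\end{proposition}

In cases (A), (B) and (D), this is the theorem of Postle and Thomas \cite[Theorem~3.8 and its consequences in Section~3]{PT2}; case (B) rests on work of Postle~\cite{Pos}. They prove that if $G$ is embedded in a surface of Euler genus $g$, then it has a subgraph $H$ with $S\subseteq V(H)$ and $|V(H)|\le\gamma(|S|+g)$ such that every $L$-coloring of $S$ either fails to extend to $H$ or extends to $G$. The set $V(H)$ is a certificate. It remains to treat case (C).

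\begin{proof}[Proof in case (C)]
Let $U$ be an inclusion-minimal certificate for $S$. Put $J=G[U]$, $n=|U|$ and $g=\eg(G)$. Since $J$ has no $4$-cycle, its triangles are edge-disjoint. Let $t$ be the number of triangles of $J$, and $e$ the number of its edges that lie in no triangle. We first show that
\begin{equation}\label{eq:euler}
7t+3e\le5(n+g).
\end{equation}
This is clear for $n\le3$. For $n\ge4$ we may assume, for the proof of \eqref{eq:euler} only, that $J$ is connected, by adding bridges within the surface. Take a cellular embedding of Euler genus at most $g$, with $f$ faces. At most $t$ faces have length three, and all others have length at least five. Hence $2|E(J)|\ge5f-2t$. Combining this with $f\ge|E(J)|-n-g$ and $|E(J)|=3t+e$ gives \eqref{eq:euler}.

By minimality, there is no nonempty $Q\subseteq U\setminus S$ such that every $L$-coloring of $J-Q$ extends to $J$. In particular, each vertex of $U\setminus S$ has degree at least four in $J$. Call such a vertex \emph{low} if its degree is four, and \emph{high} otherwise. Let there be $p$ low and $h$ high vertices.

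The degree-choosability theorem of Borodin and of Erd\H{o}s, Rubin and Taylor~\cite{ERT} says that a $2$-connected graph, other than a complete graph or an odd cycle, is colorable from any lists whose sizes are at least the degrees. It follows that every block of the subgraph induced by the low vertices is complete or an odd cycle; any other block could serve as $Q$. As there are no $4$-cycles, each block is a vertex, an edge or an odd cycle.

Let $t_i$ count the triangles with exactly $i$ vertices that are not low. Let $e_i$ count the edges in no triangle with exactly $i$ ends that are not low. Then
\begin{align}
4p&=6t_0+4t_1+2t_2+2e_0+e_1,\label{eq:low}\\
p&\ge2t_0+\tfrac45(t_1+e_0),\label{eq:blocks}\\
17h&\le6(t_1+2t_2+3t_3)+5(e_1+2e_2).\label{eq:high}
\end{align}
Equation \eqref{eq:low} sums the degrees of the low vertices. For \eqref{eq:blocks}, the sum of $|V(B)|-1$ over the blocks $B$ of the low subgraph is at most $p$. The $t_0$ triangular blocks contribute $2$ each. The other blocks have $t_1+e_0$ edges in total and contribute at least $4/5$ per edge. For \eqref{eq:high}, a high vertex of degree $D\ge5$ that lies in $j\le\lfloor D/2\rfloor$ triangles contributes $6j+5(D-2j)\ge17$ to the right side.

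Write $p=\frac{11}{36}(4p)-\frac29p$ and apply \eqref{eq:low}--\eqref{eq:high}. This gives
\[
p+h\le\frac{25}{18}t_0+\frac{1069}{765}t_1+\frac{403}{306}t_2+\frac{18}{17}t_3
+\frac{13}{30}e_0+\frac{367}{612}e_1+\frac{10}{17}e_2 .
\]
Let $\theta=1-1/2000$. Each coefficient of a $t_i$ is at most $7\theta/5=1.3993$, and each coefficient of an $e_i$ is at most $3\theta/5=0.5997$. By \eqref{eq:euler}, $n-|S|=p+h\le\theta(n+g)$. Hence $n\le2000(|S|+g)$.
\end{proof}

\begin{lemma}\label{lem:single}
If $(G,L)$ is admissible and $G$ is planar, then every precoloring of one vertex is extendable.
\end{lemma}

\begin{proof}
Every planar admissible pair is colorable; this is known in all four cases, and is the case $S=\emptyset$ of Proposition~\ref{prop:cert}. Suppose that no $L$-coloring gives $v$ the color $a\in L(v)$. For each $b\in L(v)$, take a copy of $(G,L)$ with the colors $a$ and $b$ interchanged in all lists. Identify the copies of $v$, which all have list $L(v)$. The resulting pair is planar and admissible but has no coloring, a contradiction.
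\end{proof}

For planar graphs, Theorems~\ref{thm:flex} and~\ref{thm:kwise} now follow from Theorem~\ref{thm:general}, Proposition~\ref{prop:cert} and Lemma~\ref{lem:single}.

\section{Surfaces}

We show that logarithmic edge-width removes all dependence on the genus.

\begin{lemma}\label{lem:genus}
Let $t\ge1$ be an integer. If a graph $H$ with $n\ge1$ vertices has an embedding of edge-width greater than $2t$, then $\eg(H)\le(n^{1/t}-1)n$.
\end{lemma}

\begin{proof}
Put $\alpha=n^{1/t}$. We first recall why an $n$-vertex graph of girth greater than $2t$ has at most $\alpha n-1$ edges. Let $B_i$ be the ball of radius $i$ about some vertex. There is $i\le t-1$ with $|B_{i+1}|\le\alpha|B_i|$. The edges meeting $B_i$ form a tree on $B_{i+1}$, so there are at most $\alpha|B_i|-1$ of them. Delete $B_i$ and repeat with the same $\alpha$.

By summing over components, we may assume that $H$ is connected. Cap the boundary components of a regular neighborhood of $H$ with disks. This gives a cellular embedding of some Euler genus $g'\ge\eg(H)$. Repeatedly delete an edge incident with two distinct faces, until one face remains. The resulting connected spanning subgraph $H'$ has $n-1+g'$ edges, and its regular neighborhood has connected boundary.

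No cycle of $H'$ is contractible in the original surface. Indeed, such a cycle would bound a disk, and the boundary of the neighborhood would have points both inside and outside that disk. So $H'$ has girth greater than $2t$, and $n-1+g'\le\alpha n-1$.
\end{proof}

A \emph{depth-$r$ minor} of $G$ is a simple graph obtained from a subgraph of $G$ by contracting disjoint trees of radius at most $r$. A class has \emph{bounded expansion} if, for each $r$, the depth-$r$ minors of its members have bounded average degree. Zhu~\cite{Zhu} proved that this holds if and only if $\wcol_d$ is bounded on the class for each $d$.

\begin{lemma}\label{lem:class}
\textup{(i)} The class $\G_1$ has bounded expansion.

\textup{(ii)} For every $\delta\in(0,1)$ there is $c\ge1$ such that every $H\in\G_c$ satisfies $\eg(H)\le\delta|V(H)|$.
\end{lemma}

\begin{proof}
(i) Let $G$ be embedded with Euler genus $g$ and edge-width at least $\log(g+2)$. Let $M$ be a depth-$r$ minor of $G$ with $n\ge1$ vertices. A cycle of length $\ell$ in $M$ lifts to a homotopic cycle of length at most $(2r+1)\ell$ in $G$. So $M$ inherits an embedding of edge-width at least $x=\log(g+2)/(2r+1)$.

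We claim that $\eg(M)\le\exp(8r+4)\,n$. If $n\ge g$ or $x<4$, this follows from $\eg(M)\le g$. Otherwise choose an integer $t$ with $x/4\le t<x/2$. Then $n^{1/t}\le(g+2)^{4/x}=\exp(8r+4)$, and Lemma~\ref{lem:genus} proves the claim. Since $|E(M)|\le3n+3\eg(M)$, the average degree of $M$ is bounded in terms of $r$.

(ii) Let $H$ have $n\ge1$ vertices and be embedded with Euler genus $g$ and edge-width at least $c\log(g+2)$. We may assume that $n<g/\delta$. Put
\[
t=\left\lceil\frac{\log((g+2)/\delta)}{\log(1+\delta)}\right\rceil .
\]
If $c$ is large enough in terms of $\delta$ alone, then $2t<c\log(g+2)$. As $n^{1/t}\le1+\delta$, Lemma~\ref{lem:genus} gives the result.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:flex} and~\ref{thm:kwise}]
Take $c$ from Lemma~\ref{lem:class}(ii) with $\delta=1/(3\gamma)$. Let $(G,L)$ be admissible with $G\in\G_c$, and let $U$ be an inclusion-minimal certificate for a set $S$. A certificate for $S$ in $G[U]$ is also a certificate in $G$, and so equals $U$. Applying Proposition~\ref{prop:cert} to $G[U]$ gives
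\[
|U|\le\gamma\bigl(|S|+\eg(G[U])\bigr)\le\gamma|S|+|U|/3 .
\]
Hence the system is $2\gamma$-linear.

If $|S|=1$, then $\eg(G[U])\le2\gamma\delta<1$, so $G[U]$ is planar. By Lemma~\ref{lem:single}, each precoloring of $S$ extends to $U$, and is therefore extendable. In particular, $G$ is $L$-colorable. By Lemma~\ref{lem:class}(i) and Zhu's theorem, $\wcol_d(G)$ is bounded in terms of $d$ alone. Theorem~\ref{thm:general}(b) now gives the colorings in Theorem~\ref{thm:flex}, and weighted flexibility follows by averaging over them. Theorem~\ref{thm:general}(a) gives the first assertion of Theorem~\ref{thm:kwise}.

For the second assertion, graphs of Euler genus at most $g$ form a class of bounded expansion. Their admissible list assignments are $\gamma(g+1)$-linear by Proposition~\ref{prop:cert}, so Theorem~\ref{thm:general}(a) applies again.
\end{proof}

Postle and Thomas \cite[Theorem~1.5]{PT2} extend precolorings of vertices at constant distance when the edge-width is $\Omega(g)$. The proof above shows that logarithmic edge-width is enough.

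\begin{corollary}
Let $(G,L)$ be admissible with $G\in\G_c$. If the vertices of $X\subseteq V(G)$ are pairwise at distance greater than $4\gamma$, then every precoloring of $X$ is extendable.
\end{corollary}

\begin{proof}
Use induction on $|X|$; the case $|X|\le1$ was proved above. Take a certificate $U$ for $X$ with $|U|\le2\gamma|X|$. The balls of radius $2\gamma$ in $G[U]$ about the vertices of $X$ are disjoint. So one of them, centered at $x$ say, has at most $2\gamma$ vertices, and is therefore a component of $G[U]$. Color this component by extending the precoloring of $x$. Color the rest of $U$ by extending the precoloring of $X\setminus\{x\}$. As $U$ is a certificate, the result follows.
\end{proof}

\section{Fractional coloring}

A \emph{$(6:2)$-coloring} assigns a $2$-element subset of $[6]$ to each vertex, with disjoint sets on adjacent vertices. This is a constraint system with $q=15$. A graph $H$ is \emph{critical} with respect to a proper subgraph $T$ if, for every proper subgraph $H'\supseteq T$ of $H$, some $(6:2)$-coloring of $T$ extends to $H'$ but not to $H$. We use two results of \Dv\ and Hu.
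\begin{itemize}
\item[(DH1)] \cite[Theorem~5]{DH} For every triangle-free planar graph and every vertex $x$, one can assign subsets of $[6]$ to the vertices, disjoint on adjacent vertices, so that $x$ receives three elements and every vertex receives at least two.
\item[(DH2)] \cite[Section~3.1]{DH} There is an integer $\beta\ge1$ such that if $H$ is a plane graph of girth at least five that is critical with respect to the union of facial cycles $C_1,\dots,C_j$, then $|V(H)|\le\beta\sum_i|V(C_i)|$.
\end{itemize}
Statement (DH2) is the combination of the strong hyperbolicity proved in~\cite{DH2} with the linear bound for strongly hyperbolic families in~\cite{PT2}.

\begin{lemma}\label{lem:62}
For every planar graph $G$ of girth at least five, the system of $(6:2)$-colorings is $5\beta$-linear.
\end{lemma}

\begin{proof}
Let $S\ne\emptyset$. Form a plane graph $G'$ by attaching at each $s\in S$ a new facial $5$-cycle that meets the rest of the graph only in $s$. Let $T$ be the union of these cycles. Choose a minimal subgraph $H\supseteq T$ of $G'$ such that every $(6:2)$-coloring of $T$ that extends to $H$ extends to $G'$. Either $H=T$ or $H$ is critical with respect to $T$. So $|V(H)|\le5\beta|S|$ by (DH2). Any precoloring of $S$ extends to $T$, and hence $V(H)\cap V(G)$ is a certificate for $S$ in $G$.
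\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Let $G$ be planar of girth at least five. It suffices to construct a random independent set that contains each vertex with probability at least $1/3+\xi$, for an absolute constant $\xi>0$; then $\chi_f(G)\le(1/3+\xi)^{-1}$. We start from a color class and insert a few vertices, removing their neighbors. The construction ensures that each vertex of the class can be removed by only one of its neighbors.

Let $w$ bound $\wcol_2$ on planar graphs, and order $V(G)$ so that $|R_2[v]|\le w$ for all $v$. For a non-isolated vertex $y$, let $\pi(y)$ be its least neighbor. Put
\[
A(x)=\{x\}\cup\{y\in N(x):\pi(y)\ne x\}.
\]
We claim that $|A(x)|\le2w$. The vertex $x$ and its earlier neighbors lie in $R_2[x]$. If $y\in A(x)$ and $y>x$, then $\pi(y)<x<y$, so $\pi(y)\in R_2[x]$. Distinct such vertices $y$ have distinct $\pi(y)$, because $G$ has no $4$-cycle. This proves the claim.

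By Lemma~\ref{lem:62}, we can apply Theorem~\ref{thm:general}(a) with $k=2w+1$. We obtain a random $(6:2)$-coloring $\phi$ that extends each extendable precoloring of at most $k$ vertices with probability at least an absolute constant $\eps>0$. Choose $i\in[6]$ uniformly and independently of $\phi$, and let $I_0=\{v:i\in\phi(v)\}$. Then $I_0$ is independent and contains each vertex with probability exactly $1/3$.

Let $E_x$ be the event that $I_0\cap A(x)=\emptyset$. By (DH1), for each $x$ and each element of $[6]$, some $(6:2)$-coloring avoids that element on all of $N[x]$. For $y\in N[x]$, the restriction of this coloring to $A(x)\cup\{y\}$ is an extendable precoloring of at most $k$ vertices. Hence $\Pr(E_x\text{ and }y\notin I_0)\ge\eps$. In particular,
\begin{equation}\label{eq:cond}
\Pr(E_x)\ge\eps,\qquad\text{and}\qquad\Pr(y\in I_0\mid E_x)\le1-\eps\quad\text{for all }y\in N(x).
\end{equation}

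Put $\eta=\eps^2/(2w)$. Given $I_0$, \emph{mark} the vertices independently: mark $x$ with probability $\eta/\Pr(E_x)$ if $E_x$ holds, and do not mark it otherwise. By \eqref{eq:cond}, these conditional probabilities are at most $\eta/\eps<1$. So each vertex is marked with overall probability exactly $\eta$, and two given vertices are both marked with probability at most $\eta^2/\eps$. Define
\begin{align*}
I_1&=\{v\in I_0: v\text{ has no marked neighbor}\},\\
I_2&=\{v: v\text{ is marked and has no earlier marked neighbor}\}.
\end{align*}
No marked vertex lies in $I_0$, so $I_1$ and $I_2$ are disjoint. Their union is an independent set.

If $v\in I_0$ has a marked neighbor $x$, then $v\notin A(x)$, and so $x=\pi(v)$. For non-isolated $v$, \eqref{eq:cond} therefore gives
\[
\Pr(v\in I_1)=\tfrac13-\eta\Pr(v\in I_0\mid E_{\pi(v)})\ge\tfrac13-\eta(1-\eps).
\]
The same lower bound is trivial for isolated $v$. Since $v$ has fewer than $w$ earlier neighbors,
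\[
\Pr(v\in I_2)\ge\eta-w\eta^2/\eps=\eta(1-\eps/2).
\]
Adding the two bounds gives $\Pr(v\in I_1\cup I_2)\ge1/3+\eta\eps/2$, as required.
\end{proof}

\section{Remaining questions}

Our constants are very poor, because the number of types is doubly exponential in a weak coloring number. The best values of $N$ and $c_0$ remain open. We also do not know whether Theorem~\ref{thm:kwise} holds with $\eps_k=2^{-O(k)}$.

Theorem~\ref{thm:general} applies to correspondence coloring as well. Flexibility of planar graphs for $5$-correspondence coloring would thus follow from a linear bound on certificates. Postle and Smith-Roberge~\cite{PSR} proved such a bound when $S$ is a facial cycle.

Finally, \Dv, Sereni and Volec~\cite{DSV} conjectured that Theorem~\ref{thm:frac} extends to triangle-free plane graphs without separating $4$-cycles. We have not proved this stronger statement.

\end{document}
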